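\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Kleinian Schottky groups, circles, and the rate of Fourier decay}
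\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a Schottky subgroup of $\mathrm{PSL}_2(\R)$ ($d=1$) or
$\mathrm{PSL}_2(\C)$ ($d=2$), with limit set $\Lambda$ of dimension $\delta$. Let $\sigma$ be
the optimal polynomial decay rate of oscillatory integrals against its Patterson--Sullivan
measure. We prove that
$\min\{\kappa,\delta^2/(4d+6\delta)\}\le\sigma\le\kappa$, where $\kappa=\delta$ if $d=1$, and
$\kappa$ is the least codimension in $\Lambda$ of its intersection with a circle if $d=2$.
This gives an explicit rate for every Zariski dense group, and the exact rate when $\kappa$ is
small. The proof rests on a weighted fractal uncertainty principle and uses no sum-product
estimate. It also shows that a non-elementary convex co-compact hyperbolic surface of infinite
area has finitely many resonances in $\Re s>3\delta/4+\eps$.
\end{abstract}

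\section{Introduction and main result}

\subsection{Fourier dimension}
A measure $\mu$ on $\R^d$ has \emph{polynomial Fourier decay} if
$\widehat\mu(\xi)=O(|\xi|^{-\alpha})$ for some $\alpha>0$. Its support then has Fourier
dimension, and hence Hausdorff dimension, at least $\min\{2\alpha,d\}$. Kaufman \cite{Ka} found
such measures on sets of continued fractions. Bourgain and Dyatlov \cite{BD} proved polynomial
decay for Patterson--Sullivan measures of Fuchsian Schottky groups, with a rate depending only
on the dimension $\delta$ of the limit set. Li, Naud and Pan \cite{LNP} treated Zariski dense
Schottky subgroups of $\mathrm{PSL}_2(\C)$. Baker, Khalil and Sahlsten \cite{BKS} treated
Zariski dense convex co-compact groups in all dimensions.

These proofs go through sum-product or flattening theorems and give no explicit rate. In
\cite{LNP} the rate depends on a regularity exponent coming from random walks, and the authors
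ask for its geometric meaning. The only explicit rate we know for these measures is that of
Lequen and Sahlsten \cite{LS}. It equals
$\frac{\delta(2\delta-1)}{(2\delta+1)(3-\delta)}$ and applies to Fuchsian groups with
$\delta>\frac12$.

\subsection{Main result}
Let $\F=\R$ and $d=1$, or $\F=\C$ and $d=2$. Let $\mathcal A$ be an alphabet of at least four
letters, with an involution $i\mapsto\bar i$ without fixed points. Take bounded open
topological discs $D_i\subset\C$ with disjoint closures, and maps
$\gamma_i\in\mathrm{PSL}_2(\F)$ with $\gamma_{\bar i}=\gamma_i^{-1}$ and
$\gamma_i(\widehat\C\setminus\overline{D_{\bar i}})=D_i$. They generate a Schottky group
$\Gamma$. We write $\Lambda\subset\F$ for its limit set, $\delta\in(0,d)$ for the dimension of
$\Lambda$, and $\mu$ for the Patterson--Sullivan measure.

Call $\alpha\ge0$ a \emph{decay exponent} if, for every neighborhood $\mathcal U\subset\F$ of
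$\Lambda$ and all $M,M'>0$, there is $C$ such that
\begin{equation}\label{main}
\Big|\int_\Lambda e^{i\lambda\varphi}g\,d\mu\Big|\le C|\lambda|^{-\alpha}
\qquad(\lambda\in\R,\ |\lambda|\ge1)
\end{equation}
whenever $\varphi\in C^2(\mathcal U,\R)$ and $g\in C^1(\mathcal U,\C)$ satisfy
$|\nabla\varphi|\ge M$ and $\|\varphi\|_{C^2}+\|g\|_{C^1}\le M'$. Let $\sigma$ be the supremum
of the decay exponents. The main theorem of \cite{LNP} says that $\sigma>0$ when $d=2$ and
$\Gamma$ is Zariski dense. Put
\[
\delta_\circ=\sup_{S}\dim_H(\Lambda\cap S),\qquad\kappa=\delta-\delta_\circ,
\]
where $S$ runs over the circles and lines of $\C$. When $d=1$, both ``circle'' and ``line''
mean a point, so that $\kappa=\delta$. When $d=2$, we have $\kappa>0$ if and only if $\Gamma$
is Zariski dense (see \S\ref{s:circles}).

\begin{thm}\label{thm:main}
For every Schottky group $\Gamma\subset\mathrm{PSL}_2(\F)$,
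\[
\min\Big\{\kappa,\ \frac{\delta^2}{4d+6\delta}\Big\}\ \le\ \sigma\ \le\
\min\Big\{\kappa,\ \frac\delta2\Big\},
\qquad\text{and}\qquad\sigma\ge\frac{2\delta-d}{6}.
\]
In particular, if $d=2$ and $\kappa\le\delta^2/(8+6\delta)$, then $\sigma=\kappa$.
\end{thm}

\begin{rem}
\begin{enumerate}
\item Circles are thus the only obstruction to a decay rate of order $\delta^2$. This gives a
geometric quantity which replaces the regularity exponent of \cite{LNP}. For $d=2$ and
$\delta>1$ we also get the rate $(\delta-1)/3$, which depends on $\delta$ alone.

\item The equality $\sigma=\kappa$ applies to Zariski dense groups. Start from a Fuchsian
Schottky group $\Gamma_0$, and add a generator pairing two discs of radius $\eta$ with fixed
non-real centers outside the closed discs of $\Gamma_0$. Then
$\delta_\circ\ge\delta(\Gamma_0)$. For any $s>\delta(\Gamma_0)$ and small $\eta$, formula
\eqref{cocycle} below bounds the Poincar\'e series at $s$ by a convergent geometric series. So
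$\delta\to\delta(\Gamma_0)$ and $\kappa\to0$ as $\eta\to0$.

\item For Fuchsian groups we get $\sigma\ge\delta^2/(4+6\delta)$ for all $\delta$. The bound
$(2\delta-1)/6$ exceeds that of \cite{LS} on the whole range $\frac12<\delta<1$.

\item We do not determine $\sigma$ when $\kappa>\delta^2/(4d+6\delta)$, and in particular for
Fuchsian groups. We do not know whether $\delta^2$ can be replaced by a multiple of $\delta$.

\item As in \cite{LNP}, $M\le1$ may be a small negative power of $|\lambda|$. Rescaling the
cylinders of size comparable to $M$ turns \eqref{main} into the bound
$C(M^2|\lambda|)^{-\alpha}$, with $C$ independent of $M$.
\end{enumerate}
\end{rem}

\subsection{Essential spectral gaps}
Throughout the paper we set
\[
\beta=\min\{\kappa,\delta/4\}.
\]
The uncertainty principle behind Theorem \ref{thm:main} has a second consequence.

\begin{thm}\label{thm:gap}
For every $\eps>0$, the Laplacian on $\Gamma\backslash\mathbb H^{d+1}$ has finitely many
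resonances in $\{\Re s>\delta-\beta+\eps\}$. For $d=1$ this is the half-plane
$\{\Re s>3\delta/4+\eps\}$.
\end{thm}

For surfaces, Jakobson and Naud \cite{JN} conjecture the same with $\delta/2$ in place of
$3\delta/4$. The result of \cite{BD} gives $\delta-\eps_0(\delta)$ with $\eps_0$ not explicit.
Cohen and Dyatlov \cite{CD} recently obtained explicit gaps for $\delta$ near $\frac12$. At
$\delta=\frac12$ their gap has size $\frac1{64}$, improved to $\frac1{40}$ in a revised
version. Theorem \ref{thm:gap} gives $\frac18$.

\subsection{About the proof of Theorem \ref{thm:main}}
In \S\ref{s:prelim} we collect distortion estimates and construct a weight which records how
long a word follows a circle. In \S\ref{s:decay} we linearize the phase on small cylinders and
average over the resulting frequencies, as in \cite{Ka,BKS}. These frequencies are derivatives
of elements of $\Gamma$. Their equidistribution follows from a weighted uncertainty principle,
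Proposition \ref{p:fup}.

That principle is proved in \S\ref{s:fup}. We factor the relevant matrix into block diagonal
matrices, as in the fast Fourier transform. This is the submultiplicativity argument of Dyatlov
and Jin \cite{DJ1}; see also their induction on two trees in \cite{DJ2}. Each block depends on
a dilation parameter, and a fourth moment bound gives the gain $\delta/4$ for most dilations.
That generic dilations help was observed numerically in \cite{Dy}, and fourth moments also
appear in \cite{DZ,CD}.

The main difficulty is to count the words whose derivatives keep selecting exceptional
dilations. We do this in \S\ref{s:entropy}, by an entropy argument in the spirit of
\cite{HS,Ho}.

\section{Preliminary estimates on Schottky groups}\label{s:prelim}

\subsection{Words and distortion}
All words in $\mathcal A$ are reduced. We write $ab$ only when the concatenation is reduced,
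and we restrict sums accordingly. The inverse of the word $a$ is $\bar a$. For $a$ nonempty,
write
\[
\gamma_a(z)=q_a-\frac{t_a}{z-p_a},\qquad\gamma_a'(z)=\frac{t_a}{(z-p_a)^2}.
\]
Then $q_a=\gamma_a(\infty)$ lies in the disc of the first letter of $a$. Also $p_a=q_{\bar a}$
and $t_{\bar a}=t_a$, and $t_a>0$ if $d=1$. For a reduced product $ab$ we have
$|q_b-p_a|\approx1$ and
\begin{equation}\label{cocycle}
t_{ab}=\frac{t_at_b}{(q_b-p_a)^2},\qquad q_{ab}=\gamma_a(q_b),\qquad
p_{ab}=\gamma_b^{-1}(p_a).
\end{equation}
Put $r_a=|t_a|$, $r_\emptyset=1$ and $\ell(a)=\log(1/r_a)$. Thus $r_{ab}\approx r_ar_b$,
$q_{ab}=q_a+O(r_a)$ and $p_{ab}=p_b+O(r_b)$. If $a\ne b$ have longest common prefix $c$, then
$|q_a-q_b|\approx r_c$.

Let $\Lambda_a$ be the set of limit points whose code begins with $a$. Let $Z(s)$ be the set of
nonempty words $a$ with $r_a\le s$ none of whose nonempty proper prefixes has this property.
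The cylinders $\Lambda_a$, $a\in Z(s)$, partition $\Lambda$. Finally put
\[
W(s)=\{a\ne\emptyset:\ C_0^{-1}s\le r_a\le C_0s\}.
\]
Here $C_0$ is any large constant, so that $Z(s)\subset W(s)$ for $s\le1$. Statements about
$W(s)$ hold for every $C_0$, with implied constants depending on $C_0$.

We use the following standard facts; see \cite[\S2]{BD} and \cite[\S2]{LNP}. The size $r_a$
decays exponentially with the length of $a$. The measure $\mu$ is Ahlfors $\delta$-regular, and
$\mu(\Lambda_a)\approx r_a^\delta$. We have
$\int_{\gamma E}f\,d\mu=\int_E(f\circ\gamma)|\gamma'|_{\mathbb S}^\delta\,d\mu$ for
$\gamma\in\Gamma$, where $|\gamma'|_{\mathbb S}$ is the spherical derivative. For $r\ge s$ and
$z\in\F$,
\begin{equation}\label{count}
\#\{a\in W(s):|q_a-z|\le r\}\lesssim(r/s)^\delta,
\end{equation}
and the same holds for $p_a$.

Implied constants may depend on $\Gamma$, on $\mathcal U,M,M'$, and on a small parameter
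$\eps$. The constant in an exponent $O(\eps)$ never depends on $\eps$.

\subsection{Characters and separation of variables}
Logarithms of derivatives lie in $\A=\R$ if $d=1$, and in $\A=\C/2\pi i\Z$ if $d=2$. We use the
characters
\[
\chi_\zeta(t)=\exp(i\Re(\zeta\log t)),\qquad
\zeta\in\R\ \ (d=1),\qquad\zeta\in\R+i\Z\ \ (d=2),
\]
and we write $d\zeta$ for Haar measure. We often majorize the indicator of a ball of radius $R$
by a nonnegative function whose Fourier transform is $O(R^d)$ and is supported in $B(0,1/R)$.

Multiplying by a cutoff and expanding in Fourier series gives the following fact.

\begin{lem}\label{l:sep}
Let $(\Psi_\alpha)$ be smooth functions on a neighborhood of a compact set $X\subset\R^N$, each
derivative being bounded uniformly in $\alpha$. Then
$\Psi_\alpha(x)=\sum_\nu c_\nu(\alpha)e^{i\nu\cdot x}$ on $X$, where $\nu$ runs over a lattice
and $\sum_\nu\sup_\alpha|c_\nu(\alpha)|\lesssim\sup_\alpha\|\Psi_\alpha\|_{C^{N+1}}$.
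\end{lem}

\subsection{Words near a circle}\label{s:circles}
The next lemma is an instance of Furstenberg's microset argument \cite{Fu}.

\begin{lem}\label{l:circle}
For every $\eps>0$ we have, uniformly over all circles and lines $S$,
\[
\#\{b\in W(s):\dist(q_b,S)\le C_0s\}\lesssim s^{-\delta_\circ-\eps}.
\]
\end{lem}

\begin{proof}
For $d=1$ this follows from \eqref{count}. Let $d=2$. Suppose that there are $s_i\to0$, circles
$S_i$, and sets $X_i$ of at least $s_i^{-\alpha}$ such words, with
$\delta_\circ<\alpha\le\delta$. Fix $\alpha'\in(\delta_\circ,\alpha)$. Let $n_i(a)$ be the
number of words of $X_i$ with prefix $a$, and choose $a=a_i$ maximizing $n_i(a)r_a^{-\alpha'}$.
Comparing with the empty word gives
$s_i^{-\alpha}\le n_i(a)r_a^{-\alpha'}\lesssim(r_a/s_i)^\delta r_a^{-\alpha'}$. Hence
$r_a/s_i\to\infty$.

Choose $b$ uniformly among the nonempty words with $ab\in X_i$, and let $\nu_i$ be the law of
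$q_b$. By maximality, $b$ begins with a given word $c$ with probability $O(r_c^{\alpha'})$.
Moreover $\nu_i$ is supported within $O(s_i/r_a)$ of $\Lambda$ and of $\gamma_a^{-1}S_i$. A
weak limit $\nu$ is therefore carried by $\Lambda\cap S$, for some circle, line or point $S$,
and it satisfies $\nu(\Lambda_c)\lesssim r_c^{\alpha'}$. The mass distribution principle gives
$\dim_H(\Lambda\cap S)\ge\alpha'$, a contradiction.
\end{proof}

For $d=2$, the group $\Gamma$ fails to be Zariski dense exactly when $\Lambda$ lies in a circle
or line \cite[\S1.3]{LNP}, and then $\kappa=0$. Otherwise no cylinder lies in a circle or line,
because suitable images of a cylinder under $\Gamma$ exhaust $\Lambda$ minus a point. By
compactness, there is then $k$ such that each $S$ misses some subcylinder of length $k+1$ of
each $\Lambda_i$. Apply this to the sets $\gamma_a^{-1}S$. It shows that the cylinders of
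length $jk+1$ meeting $S$ have total measure at most $(1-c)^j$, with $c>0$ independent of $S$.
Hence $\kappa>0$.

\subsection{A weight adapted to circles}
For a line $\cL$ and a nonempty word $w$, put
\[
\mathcal N(\cL,w,s)=\{b\in W(s):\ \dist(q_{wb},\cL)\le C_0r_ws\}.
\]
For $b$ in this set, $q_b$ lies within $O(s)$ of the circle $\gamma_w^{-1}\cL$. This circle
passes through $p_w$.

\begin{prop}\label{p:weight}
For every $\eps>0$ there is a function $\fb\ge0$ on words with the following properties.
\begin{enumerate}
\item[\textup{(W1)}] $\fb(ab)=\fb(a)+\fb(b)+O(1)$ and $\fb(a)\le\ell(a)+O(1)$.
\item[\textup{(W2)}] $\#\{a\in W(s):\fb(a)\ge h\}\lesssim s^{-\delta-\eps}e^{-\beta h}$ for all
$h\ge0$.
\item[\textup{(W3)}] The function $V=\beta\fb+\frac\delta4(\ell-\fb)$ satisfies
$\sum_{b\in\mathcal N(\cL,w,s)}e^{V(b)}\lesssim s^{-\delta-\eps}$, uniformly in $\cL$ and $w$.
\end{enumerate}
\end{prop}

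Note that $V$ is additive up to $O(1)$, and that $\beta\ell-O(1)\le V\le\frac\delta4\ell$.

\begin{proof}
If $\kappa\ge\delta/4$, take $\fb=0$ and apply Lemma \ref{l:circle}. Assume now that $d=2$ and
$\beta=\kappa<\delta/4$. It suffices to obtain $O(\eps)$ in place of $\eps$. Fix $s_2$ very
small in terms of $\eps$, and put $s_1=s_2^\eps$ and $\ell_i=\log(1/s_i)$. Let $\mathbf D$ be
the union of the closed discs $\overline{D_i}$. Let $\mathcal S$ consist of the lines, and the
circles of radius at least $c_0$, which meet a fixed bounded neighborhood of $\mathbf D$. Say
that $v\in Z(s_2)$ \emph{lies on} $S$ if $\dist(q_v,S)\le Ks_2$. The small constant $c_0$ and
the large constant $K$ depend only on $\Gamma$.

\medskip\noindent\emph{Step 1: a word predicts its circle.}
Choose $S_1,S_2,\ldots\in\mathcal S$ successively, for as long as possible, so that more than
$s_2^{-3\delta/4}$ words lie on $S_i$ and on no earlier circle. This produces
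$O(s_2^{-\delta/4})$ circles. Let $S(v)$ be the first of them on which $v$ lies, if there is
one. Call $v$ \emph{regular} for $S\in\mathcal S$ if $S(v)$ is defined and every point of
$S\cap\mathbf D$ is within $s_1$ of $S(v)$. We claim that
\begin{equation}\label{irregular}
\#\{v\in Z(s_2):\ v\text{ lies on }S\text{ and is not regular for }S\}
\le s_2^{-3\delta/4-\eps}.
\end{equation}

Each $S\in\mathcal S$ is the zero set of a polynomial $P_S$ of norm one in the real span of
$|z|^2,\Re z,\operatorname{Im}z,1$. On bounded sets, $|P_S|\approx\dist(\cdot,S)$. Let
$z_1,z_2,z_3\in\mathbf D$ have mutual distances at least $r$. The polynomial
\[
\Re\frac{(z-z_2)\overline{(z-z_3)}}{(z_1-z_2)\overline{(z_1-z_3)}}
\]
belongs to this span and has norm $O(r^{-2})$. It equals $1$ at $z_1$ and $0$ at $z_2,z_3$.
Suppose that the three points are within $Ks_2$ of both $S$ and $S_i$. By Lagrange
interpolation, $P_S$ and $P_{S_i}$ are then within $O(s_2/r^2)$ of the one-dimensional space of
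polynomials vanishing at these points. So $P_S=\pm P_{S_i}+O(s_2/r^2)$.

Take for $r$ a large constant times $(s_2/s_1)^{1/2}$. Then either $S\cap\mathbf D$ is within
$s_1$ of $S_i$, or the points $q_v$, for $v$ lying on both circles, are covered by two discs of
radius $r$. In the second case there are $O((s_1s_2)^{-\delta/2})$ such words, by
\eqref{count}. Also, at most $s_2^{-3\delta/4}$ words on $S$ have $S(v)$ undefined. Summing
over $i$ and using $\delta<2$ proves \eqref{irregular}.

\medskip\noindent\emph{Step 2: the weight.}
An occurrence of $u\in Z(s_1)$ in a word $a$ is \emph{circular} if it is immediately followed
in $a$ by some $v\in Z(s_2)$ such that $S(v)$ is defined and $\dist(p_u,S(v))\le Ks_1$. Let
$\fb(a)$ be $(1-\eps)\ell_1$ times the largest number of disjoint circular occurrences in $a$.
A word with $k$ disjoint occurrences has $\ell(a)\ge k(\ell_1-C_\Gamma)-C_\Gamma$. Cutting a
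word destroys boundedly many occurrences. This gives (W1).

For (W2), put $\ell=\log(1/s)$ and count the words with $k$ marked disjoint circular
occurrences. Fix the sizes of the $k+1$ gaps up to a factor $2$. Since
$k\lesssim1+\ell/\ell_1$, there are $O(e^{\eps\ell})$ ways of doing so, and factors
$C_\Gamma^k$ are also $O(e^{\eps\ell})$. Now read the word from right to left. A gap of size
$r$ has $O(r^{-\delta})$ possible values. A marked word $u$ has
$O(s_1^{-\delta_\circ-\eps})$ possible values by Lemma \ref{l:circle}, because $S(v)$ has
already been read. The total is $O(e^{(\delta+O(\eps))\ell}e^{-\kappa k\ell_1})$. Summing over
$k\ge h/\ell_1$ gives (W2).

\medskip\noindent\emph{Step 3: proof of \textup{(W3)}.}
Parse $b\in\mathcal N(\cL,w,s)$ from left to right as follows. Cut off the next subword
$u\in Z(s_1)$, and look at the subword $v\in Z(s_2)$ which follows it. Let $a$ be the part of
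$wb$ ending with $u$, and put $S=\gamma_a^{-1}\cL$. Then $v$ lies on $S$, and $S$ contains
$p_a=p_u+O(s_1)$. In particular $S\in\mathcal S$, since $|q_v-p_a|\approx1$.

If $v$ is regular for $S$, then $u$ is circular, and we continue from the end of $u$. Otherwise
we cut off $v$ too, and continue from its end. We stop when only a fixed, sufficiently large
number of letters remains.

Suppose that there are $k_1$ steps of the first kind and $k_2$ of the second. Then
$\ell(b)=k_1\ell_1+k_2\ell_2+O(\eps\ell)+O(1)$ and $\fb(b)\ge(1-\eps)k_1\ell_1$. Hence
\[
V(b)\le\kappa k_1\ell_1+\tfrac\delta4k_2\ell_2+O(\eps\ell)+O(1).
\]
Given the letters before it, each $u$ has $O(s_1^{-\delta_\circ-\eps})$ possible values by
Lemma \ref{l:circle}. Each $v$ which is cut off is counted by \eqref{irregular}. So a given
sequence of steps arises from
$O(\exp(\delta_\circ k_1\ell_1+\frac{3\delta}4k_2\ell_2+O(\eps\ell)))$ words. There are
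$O(e^{\eps\ell})$ sequences of steps, and (W3) follows.
\end{proof}

\section{Uncertainty and decay of oscillatory integrals}\label{s:decay}

From now on we fix a small $\eps>0$ and the functions $\fb,V$ of Proposition \ref{p:weight}.
For a word $w$, possibly empty, consider the matrix
\[
\cM(\zeta,w,R)=\Big(e^{(V(y)+V(\bar x))/2}\,\chi_\zeta(t_{ywx})\Big)_{y,x\in W(1/R)}.
\]
An entry is zero when $ywx$ is not reduced. Let $\cM_0(\zeta,w,R)$ be the same matrix without
the weights. We write $\|\cdot\|$ for the $\ell^2$ operator norm. The key estimate is the
following one, proved in \S\ref{s:fup}.

\begin{prop}\label{p:fup}
If $R\ge1$ and $|\zeta|r_w\approx R$, then $\|\cM(\zeta,w,R)\|\lesssim R^{\delta+6\eps}$. In
particular $\|\cM_0(\zeta,w,R)\|\lesssim R^{\delta-\beta+6\eps}$.
\end{prop}

\subsection{Reduction to sums over derivatives}
We may assume that $\lambda$ is large and positive. For $d=2$ put
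$\varphi'=\partial_x\varphi-i\partial_y\varphi$, so that the differential of $\varphi$ is
$z\mapsto\Re(\varphi'z)$. For $d=1$ the sign of $\varphi'$ plays no role, because the function
$F_J$ below is even, and we replace $\varphi'$ by $|\varphi'|$ inside characters.

\begin{lem}\label{l:linear}
Let $L$ be large, $\lambda=L^2/s$ and $\cW\subset W(s)$. Suppose that each $w\in\cW$ has a
chosen prefix $w^0$ with $r_{w^0}\lesssim1/L$. For $J\in Z(1/L)$ put
\[
S_J(\zeta)=s^\delta\sum_{w\in\cW}\chi_\zeta\big(\varphi'(q_{w^0})\gamma_w'(q_J)\big),
\]
the sum being over those $w$ for which $wJ$ is reduced. Then
\[
\sum_{w\in\cW}\Big|\int_{\Lambda_w}e^{i\lambda\varphi}g\,d\mu\Big|\lesssim
L^{-\delta/2}\Big(L^{-\delta}\sum_J\int_{|\zeta|\le L}|S_J(\zeta)|^2d\zeta\Big)^{1/2}.
\]
\end{lem}

\begin{proof}
Let $\mu_J$ be the image of $L^\delta\mu|_{\Lambda_J}$ under $x\mapsto L(x-q_J)$. It is
supported in a fixed ball. Put
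\[
F_J(\xi)=\sup_h\Big|\int e^{i\Re(\xi x)}h(x)\,d\mu_J(x)\Big|,
\]
the supremum being over functions with $|h|\le1$ which are $1$-Lipschitz on that ball. Then
$F_J(\xi)\approx F_J(\xi')$ when $|\xi-\xi'|\lesssim1$. We claim that
\begin{equation}\label{L2}
\int_{|\xi|\lesssim L}F_J(\xi)^2\,d\xi\lesssim L^{d-\delta}.
\end{equation}
For a dyadic cube $Q$, expanding the square gives
$\int_{|\xi|\lesssim L}|\int_Qe^{i\Re(\xi x)}d\mu_J|^2d\xi\lesssim L^{d-\delta}\mu_J(Q)$. Each
$h$ is a telescoping sum $\sum_j\sum_Qc_Q1_Q$, where $Q$ has side $2^{-j}$ and
$|c_Q|\lesssim2^{-j}$. At level $j$ we have $\sum_Q\mu_J(Q)^{1/2}\lesssim2^{j\delta/2}$. Since
$\delta<2$, Minkowski's inequality gives \eqref{L2}.

On a ball of radius $O(1/L)$ about $q_J$, the derivative of $\lambda\varphi\circ\gamma_w$
equals $\lambda\varphi'(q_{w^0})\gamma_w'(q_J)+O(L)$. The equivariance of $\mu$ therefore gives
\[
\Big|\int_{\Lambda_{wJ}}e^{i\lambda\varphi}g\,d\mu\Big|\lesssim
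s^\delta L^{-\delta}F_J(Le^{z_w}),\qquad
e^{z_w}=s^{-1}\varphi'(q_{w^0})\gamma_w'(q_J).
\]
Here $\Re z_w$ is bounded. Let $G(z)=F_J(Le^z)1_{|\Re z|\le C}$, with $C$ large. By \eqref{L2},
$\|G\|_{L^2(\A)}\lesssim L^{-\delta/2}$. Take $k_L\ge0$ on $\A$ with $k_L\gtrsim L^d$ on
$B(0,1/L)$, and with Fourier transform bounded and supported in $|\zeta|\le L$. Then
$G(z_w)\lesssim G*k_L(z_w)$. By Fourier inversion and Cauchy--Schwarz,
\[
s^\delta\sum_wG(z_w)\lesssim L^{-\delta/2}\|S_J\|_{L^2(|\zeta|\le L)}.
\]
Sum over the $O(L^\delta)$ words $J$, and apply Cauchy--Schwarz again.
\end{proof}

\begin{lem}\label{l:average}
Let $R\ge2$ and $s,s'\lesssim1/R$. For arbitrary $\theta_a\in e^{\A}$ and $|h_a|\le1$,
\[
s'^{\,\delta}\sum_{b\in W(s')}\int_{|\zeta|\le R}
\Big|s^\delta\sum_{a\in W(s)}h_a\,\chi_\zeta\Big(\frac{\theta_a}{(q_b-p_a)^2}\Big)\Big|^2d\zeta
\lesssim R^{d-\delta}\log R .
\]
\end{lem}

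\begin{proof}
Expand the square. The left side is at most $O(R^ds^{2\delta}s'^{\,\delta})$ times the number
of triples $(a,a',b)$ for which the two arguments of $\chi_\zeta$ have logarithms within $1/R$
of each other. For fixed $a,a'$, this confines $(q_b-p_a)/(q_b-p_{a'})$ to two balls of radius
$O(1/R)$. Hence it confines $q_b$ to two balls of radius $O(1/(R|p_a-p_{a'}|))$. By
\eqref{count}, the sum over $b$ contributes $O(\min\{1,(R|p_a-p_{a'}|)^{-\delta}\})$. Summing
dyadically in $|p_a-p_{a'}|$, again by \eqref{count}, gives the result.
\end{proof}

Take $\lambda=L^3$, $\cW=Z(1/L)$ and $w^0=w$. The two lemmas bound the integral in \eqref{main}
by $O(L^{d/2-\delta}\log L)$. This proves that $\sigma\ge(2\delta-d)/6$.

\subsection{End of the proof of the lower bound}
Put
\[
\sigma_0=\min\Big\{\kappa,\frac{\delta^2}{4d+6\delta}\Big\}\le\beta,\qquad
A=1+\frac{2d}\delta\ge3,\qquad\text{so that}\quad\sigma_0(A+2)\le\frac\delta2 .
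\]

\noindent\emph{Step 1: a stopping time.}
Let $s_0=\lambda^{-\eps^2}$ and $\ell_0=\log(1/s_0)$. Call the words of $Z(s_0)$ \emph{atoms}.
The \emph{type} of an atom $a$ is the pair
$(\lfloor\fb(a)\rfloor,\lfloor\fb(\bar a)\rfloor)$. Its \emph{free length} $f(a)$ is $\ell_0$
minus the mean of these two integers. Thus $-O(1)\le f(a)\le\ell_0$.

The code of a limit point splits uniquely into atoms $a_1a_2\cdots$. Stop at the first $N\ge1$
such that
\begin{equation}\label{stop}
f:=f(a_1)+\dots+f(a_N)\ge A\log L,\qquad\text{where }s=s_0^N,\quad L=(\lambda s)^{1/2}.
\end{equation}
Then $N\le\eps^{-2}+2$, and $f\le A\log L+O(\ell_0)$ by minimality. Group the resulting words
$a_1\cdots a_N$ according to their sequence of types. There are $O(\lambda^\eps)$ classes. Fix
one class $\cW$; the numbers $N,s,L,f$ are constant on it. It suffices to show that $\cW$
contributes $O(\lambda^{-\sigma_0+O(\eps)})$ to \eqref{main}.

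Put $\fm=(se^f)^{\sigma_0}$. Apply (W2) to each atom and to its inverse, and take the geometric
mean. Using also $s=L^2/\lambda$, we get
\begin{equation}\label{mass}
s^\delta\#\cW\lesssim\lambda^{O(\eps)}\fm,\qquad
\fm\le\lambda^{-\sigma_0+O(\eps)}L^{\sigma_0(A+2)}.
\end{equation}
This is enough if $L\le\lambda^\eps$, so assume that $L>\lambda^\eps$. Then
$\fm\le\lambda^{-\sigma_0+O(\eps)}L^{\delta/2}$. Also $\log(1/s)\ge f\ge3\log L$, so we may let
$w^0$ consist of the first $\lceil\log L/\ell_0\rceil$ atoms of $w$. By Lemma \ref{l:linear},
it remains to prove that
\begin{equation}\label{goal}
L^{-\delta}\sum_J\int_{|\zeta|\le L}|S_J(\zeta)|^2d\zeta\lesssim\lambda^{O(\eps)}\fm^2 .
\end{equation}
The range $|\zeta|\le\lambda^\eps$ is covered by \eqref{mass}. We therefore consider a dyadic
range $R/2<|\zeta|\le R$ with $\lambda^\eps\le R\le L$.

\medskip\noindent\emph{Step 2: a product of matrices.}
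Let $\nu=\lceil\log R/\ell_0\rceil+1$ and $R'=s_0^{-\nu}$. Write $w=b_0b_1\cdots b_k$, where
$b_1,\dots,b_k$ consist of $\nu$ atoms each, and $k$ is maximal subject to $b_0$ containing
$w^0$. Then
\[
1\le k\le2/\eps,\qquad\ell(b_0b_1)\le3\log L+O(\ell_0).
\]
Put $b_{k+1}=J$. The chain rule gives
\[
\gamma_w'(q_J)=\prod_{i=0}^k\frac{t_{b_i}}{(z_i-p_{b_i})^2},\qquad
z_i=q_{b_{i+1}\cdots b_{k+1}}.
\]
For $1\le i\le k$, let $x_i$ be the prefix of $b_{i+1}$ in $Z(1/R)$, and let $y_i$ be the
suffix of $b_i$ with $\bar y_i\in Z(1/R)$. In the denominators we replace $z_0$ by $q_{b_1}$.
For $i\ge1$ we replace $z_i$ by $q_{x_i}$ and $p_{b_i}$ by $p_{y_i}$.

These changes are $O(1/R)$. They multiply $\chi_\zeta(\gamma_w'(q_J))$ by a smooth function of
the bounded quantities
\[
q_{b_i},\quad p_{b_i},\quad Rt_{b_i},\quad R(q_{b_{i+1}}-q_{x_i}),\quad R(p_{b_i}-p_{y_i}),
\]
whose derivatives are bounded uniformly in $\zeta$ and $R$. Each of these quantities depends on
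a single block. By Lemma \ref{l:sep}, we may therefore make the changes at the cost of
unimodular factors, each depending on one block and not on $\zeta$.

Up to such factors, $S_J(\zeta)$ becomes $(T_k\cdots T_1v_\zeta)(J)$. Here $v_\zeta(b_1)$ is a
sum over $b_0$ of the kind in Lemma \ref{l:average}, with
$\theta_{b_0}=\varphi'(q_{w^0})t_{b_0}$. By \eqref{cocycle}, up to unimodular functions of
$b_i$ and of $b_{i+1}$,
\[
(T_iv)(b_{i+1})=R'^{-\delta}\sum_{b_i}\chi_\zeta(t_{y_ix_i})\,v(b_i).
\]
Each block runs over the words with the prescribed types.

\medskip\noindent\emph{Step 3: norms.}
Give each of $b_1,\dots,b_k$ the mass $R'^{-\delta}$, and give $J$ the mass $L^{-\delta}$. By
\eqref{count}, a given value of $x_i$ or $y_i$ comes from blocks of total mass
$O(R^{-\delta})$. So Proposition \ref{p:fup} bounds the norm of $T_i$ between the corresponding
$L^2$ spaces:
\[
\|T_i\|\lesssim R^{6\eps}\max e^{-(V(y_i)+V(\bar x_i))/2}.
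\]
We have $V(y_i)=V(b_i)+O(\ell_0)$. For $i<k$ we have
$V(\bar x_i)=V(\bar b_{i+1})+O(\ell_0)$, while $V(\bar x_k)\ge-O(1)$. The types determine
$V(b_i)$ and $V(\bar b_i)$ up to $O(1)$; let $V_i$ be their mean. Then
\[
\sum_{i=0}^kV_i=\beta\Big(\log\frac1s-f\Big)+\frac\delta4f+O(1)\ge
\log\frac1\fm+\frac\delta4f-O(1),\qquad
V_0+V_1\le\frac{3\delta}4\log L+O(\ell_0).
\]
Since $R^k\le1/s$ and $k\ell_0=O(\eps\log\lambda)$, we obtain from \eqref{stop}
\[
\prod_{i=1}^k\|T_i\|\lesssim\lambda^{O(\eps)}e^{-(V_2+\dots+V_k)}
\lesssim\lambda^{O(\eps)}\fm\,L^{3\delta/4-A\delta/4}
=\lambda^{O(\eps)}\fm\,L^{(\delta-d)/2}.
\]
Lemma \ref{l:average} gives
$\int_{|\zeta|\le R}\|v_\zeta\|^2d\zeta\lesssim L^{d-\delta}\log L$. This proves \eqref{goal}.
As $\eps$ is arbitrary, $\sigma\ge\sigma_0$. \qed

\subsection{The upper bound}
Linear phases give $\sigma\le\delta/2$, since Fourier dimension is at most Hausdorff dimension.
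It remains to show that $\sigma\le\kappa$ when $d=2$. This is an instance of the principle that
flatness obstructs Fourier decay; compare \cite{Fr}.

Let $S$ be a circle or line, defined by a polynomial $P$ with $\nabla P\ne0$ on $S$. Choose a
finite union of cylinders $\Lambda'\supset\Lambda\cap S$ on which $\nabla P\ne0$. Let
$(\varphi,g)=(P,1)$ near $\Lambda'$, and $(\varphi,g)=(\Re z,0)$ near
$\Lambda\setminus\Lambda'$. Take a Schwartz function $\psi\ge1_{[-1,1]}$. If $\alpha<1$ is a
decay exponent, then
\[
\mu\{z\in\Lambda':|P(z)|\le\eta\}\le\int\psi(\varphi/\eta)\,g\,d\mu
\lesssim\eta\int|\widehat\psi(\eta\lambda)|\,|\lambda|^{-\alpha}d\lambda\lesssim\eta^\alpha .
\]
By Ahlfors regularity, $\Lambda\cap S$ is covered by $O(\eta^{\alpha-\delta})$ balls of radius
$\eta$. Thus $\dim_H(\Lambda\cap S)\le\delta-\alpha$ whenever this set is nonempty. Hence
$\alpha\le\kappa$, and Theorem \ref{thm:main} is proved. \qed

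\subsection{Proof of Theorem \ref{thm:gap}}
Put $\beta'=d/2-\delta+\beta$. If $\beta'\le0$, the claim is the classical finiteness of the
discrete spectrum. If $\beta'>0$, we use \cite[Theorem 3]{DZ}. It gives finitely many
resonances in $\{\Re s>d/2-\beta'+\eps\}$, for all $\eps>0$, under the following hypothesis.
For each $\eps>0$ there is $\vartheta<1$ such that, for every $C$ and every smooth $\psi$
supported off the diagonal, the operator on $L^2(\mathbb S^d)$ with kernel
\[
h^{-d/2}|x-y|^{2i/h}\psi(x,y),
\]
restricted on both sides to the $Ch^\vartheta$-neighborhood of $\Lambda$, has norm
$O(h^{\beta'-\eps})$.

A M\"obius change of variables multiplies $|x-y|^{2i/h}$ by unimodular functions of $x$ and of
$y$. After a finite partition we may therefore work in $\F$, with $x$ and $y$ in different
discs $D_i$. Write $x=q_a+h^\vartheta u$ and $y=q_b+h^\vartheta u'$, with $a,b\in Z(h)$ and
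$u,u'$ bounded. The kernel is $h^{-d/2}|q_a-q_b|^{2i/h}$ times a function of $(q_a,u,q_b,u')$
whose $C^k$ norm is $O(h^{-k(1-\vartheta)})$. Up to unimodular row and column factors,
$|q_a-q_b|^{2i/h}=\chi_{-1/h}(t_{\bar ba})$. By Lemma \ref{l:sep} and Proposition \ref{p:fup},
the norm is $O(h^{d/2-\delta+\beta-6\eps-O(1-\vartheta)})$. Take $\vartheta$ close to $1$. \qed

\section{Proving the uncertainty principle}\label{s:fup}

\subsection{A non-concentration statement}
Let $1/\rho$ be a large integer. The \emph{cells of level $m$} in $\F$ are the cubes of the
grid $\rho^m\Z^d$. We use the same cells in $\A$, stretched by $2\pi$ in the imaginary
direction. A set $E\subset\A\times\F$ is \emph{$m$-thin} if it is a union of products of closed
cells of level $m$, in which each cell of $\F$ is paired with at most $\rho^{-(d-\eps/2)m}$
cells of $\A$.

\begin{prop}\label{p:nc}
Let $\rho$ be small enough. For every $m_0$ there are $m_1\ge m_0$ and $n_0$ with the following
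property. Let $n\ge n_0$ and $s_*\in[\rho,1]$, and let $E_{j,m}$ be $4m$-thin sets, for
$1\le j\le n$ and $m_0\le m\le m_1$. For $x\in Z(s_*\rho^n)$, denote by $x_j$ its prefix in
$Z(s_*\rho^j)$. Let $X$ be the set of those $x$ for which at least $(1-2\eps)n$ indices $j$
satisfy
\begin{equation}\label{thin}
\Big(\log\frac{t_{x_j}}{s_*\rho^j},\ p_{x_j}\Big)\in E_{j,m}
\qquad\text{for all }m\in[m_0,m_1].
\end{equation}
Then $\sum_{x\in X}e^{V(\bar x)}\le\rho^{-(\delta+6\eps)n}$.
\end{prop}

This is proved in \S\ref{s:entropy}. Here we deduce Proposition \ref{p:fup} from it.

Call $B$ \emph{admissible} if, for every $C_0$, we have $\|\cM(\zeta,w,R)\|\lesssim R^B$
whenever $C_0^{-1}\le|\zeta|r_w/R\le C_0$. The exponent $2\delta$ is trivially admissible. It
is therefore enough to prove the following implication:
\begin{equation}\label{bootstrap}
B\ge\delta+6\eps\text{ is admissible}\quad\Longrightarrow\quad
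\max\{B-\eps^2,\ \delta+6\eps\}\text{ is admissible}.
\end{equation}
Fix $B$ and $C_0$. We then choose $\rho$, $m_0$ and $m_1$, in this order, and let
$R\to\infty$. Constants in this section do not depend on $\rho$ unless we say so. The sets $W$
and the matrices $\cM,\cM_0$ at scales $\rho^m$ are taken with a larger constant, depending
only on $C_0$ and $\Gamma$.

We will use the following consequence of \eqref{cocycle}, for nonempty words:
\begin{equation}\label{cross}
t_{yvx}=\frac{t_{yv}\,t_{vx}}{t_v}\Big(1-\frac{t_v}{(q_x-p_v)(q_v-p_y)}\Big)^{-2}.
\end{equation}

\subsection{Resonant words are rare}
Let $v$ be a word with $|\zeta|r_v\approx1$. Call it \emph{$m$-resonant} if $v=y'v'$ with
$y'\in W(\rho^m)$ and
\[
\|\cM_0(\zeta,v',\rho^{-m})\|>\rho^{-(3\delta/4+\eps)m}.
\]

\begin{lem}\label{l:rare}
Let $m\ge m_0$, with $m_0$ large, and let $R$ be large in terms of $m$. Fix $p,q\in\F$.
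Consider the $m$-resonant words $v$ with $p_v=p+O(\rho^{4m})$ and $q_v=q+O(\rho^{4m})$. The
$O(\rho^{4m})$-neighborhood of the set of their values $\log t_v$ has measure at most
$\rho^{3\eps m}$ in $\A$.
\end{lem}

\begin{proof}
By \eqref{count}, there are $O(1)$ possible words $y'$. Fix one. By \eqref{cocycle}, there are
$q'$ and $c$, independent of $v$, such that
\[
q_{v'}=q'+O(\rho^{3m}),\qquad p_{v'}=p+O(\rho^{3m}),\qquad
\log t_{v'}=\log t_v+c+O(\rho^{3m}).
\]
Put $H=\rho^{-m}$ and
\[
\mathsf A(\eta)=\Big(\exp\Big(i\Re\frac{\eta}{(q_x-p)(q'-p_y)}\Big)\Big)_{y,x},
\]
where $x,y\in W(\rho^m)$ are such that $yv'x$ is reduced. This index set depends only on $p$
and $q'$.

Let $\tau=\log t_v+O(\rho^{4m})$ and $\eta=2\zeta e^{\tau+c}$, so that $|\eta|\approx H$. By
\eqref{cross}, the entries of $\cM_0(\zeta,v',H)$ agree with those of $\mathsf A(\eta)$, up to
unimodular row and column factors and an error $O(H^{-2})$. This error changes the norm by
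$O(H^{\delta-2})$. Hence $\|\mathsf A(\eta)\|\ge\frac12H^{3\delta/4+\eps}$.

On the other hand $\|\mathsf A\|^4\le\operatorname{tr}(\mathsf A\mathsf A^*)^2$. Expanding the
trace and using \eqref{count} dyadically, we get
\[
\int_{|\eta|\lesssim H}\|\mathsf A(\eta)\|^4d\eta\lesssim
H^d\,\#\big\{(x,\tilde x,y,\tilde y):|q_x-q_{\tilde x}||p_y-p_{\tilde y}|\lesssim H^{-1}\big\}
\lesssim H^{d+3\delta}\log H .
\]
By Chebyshev's inequality, the values of $\tau$ lie in a set of measure
$O(H^{-4\eps}\log H)$.
\end{proof}

\subsection{Proof of Proposition \ref{p:fup}: the factorization}
Choose $n$ with $\rho^{-n}\le R<\rho^{-n-1}$. Let $y,x\in W(1/R)$ and $0<j<n$. Denote by $x_j$
the prefix of $x$ in $Z(\rho^j)$, and by $y_j$ the suffix of $y$ with
$\bar y_j\in Z(\rho^{-j}/R)$. Put $x_0=y_n=\emptyset$, $x_n=x$ and $y_0=y$. The words
\[
v_j=y_jwx_j\qquad(0\le j\le n)
\]
all satisfy $|\zeta|r_{v_j}\approx1$.

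We attach to $(y,x)$ a \emph{path} from $0$ to $n$. Suppose that the path is at $j$. If
$4m_1\le j\le n-4m_1$ and $v_j$ fails to be $m$-resonant for some $m\in[m_0,m_1]$, the path
\emph{jumps} to $j+m$, with the least such $m$. Otherwise it moves to $j+1$. This decision
depends only on $(x_j,y_j)$. There are at most $2^n$ paths.

\begin{lem}\label{l:path}
Fix a path whose jumps have total length $G$. The matrix obtained from $\cM(\zeta,w,R)$ by
keeping only the entries with this path has norm at most
$C_\rho\,C^n\rho^{-B(n-G)-(\delta+\eps)G}$, where $C$ does not depend on $\rho$.
\end{lem}

\begin{proof}
Write $\chi_\zeta(t_{ywx})$ as $\chi_\zeta(t_{yw})$ times the product, over the steps $j\to j'$
of the path, of $\chi_\zeta(t_{ywx_{j'}}/t_{ywx_j})$. For one step put
\[
x_{j'}=x_jx',\qquad y_j=y'y_{j'},\qquad y=y''y_j .
\]
By \eqref{cross},
\[
\frac{t_{ywx_{j'}}}{t_{ywx_j}}=\frac{t_{y_jwx_{j'}}}{t_{v_j}}
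\Big(1-\frac{t_{v_j}}{(q_{x'}-p_{v_j})(q_{v_j}-p_{y''})}\Big)^{-2},
\]
where the last factor is absent when $j=0$. Since $|\zeta t_{v_j}|\approx1$, applying
$\chi_\zeta$ to that factor gives a smooth function of $(q_{x'},p_{y''})$ with bounded
derivatives.

Expand this function by Lemma \ref{l:sep}. The coefficients depend on $(x_j,y_j)$, and each
exponential is a function of $x$ times a function of $y$. Likewise $e^{(V(y)+V(\bar x))/2}$ is
the product over the steps of $e^{(V(y')+V(\bar x'))/2}$, times a function of $x$ and a
function of $y$ which are at most $C^n$.

At the cost of a factor $C^n$, it thus suffices to bound matrices which are products, over the
steps, of functions
\[
K(x_{j'},y_j)=c(x_j,y_j)\,e^{(V(y')+V(\bar x'))/2}\,\chi_\zeta(t_{y_jwx_{j'}}),\qquad|c|\le1.
\]
Here $c$ vanishes unless the decision taken at $(x_j,y_j)$ is to go to $j'$.

Let $\mathcal H_j$ be the $\ell^2$ space of pairs $(x_j,y_j)$. Our matrix is the kernel of the
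composition, from $\mathcal H_0$ to $\mathcal H_n$, of the operators
\[
\mathcal H_j\to\mathcal H_{j'},\qquad
f\mapsto\Big((x_{j'},y_{j'})\mapsto\sum_{y'}K(x_{j'},y'y_{j'})\,f(x_j,y'y_{j'})\Big).
\]
Each of these operators is block diagonal, with blocks indexed by $(x_j,y_{j'})$. Apart from
the last step, a block is a submatrix of $\cM(\zeta,y_{j'}wx_j,\rho^{j-j'})$ whose row $y'$ is
multiplied by $c(x_j,y'y_{j'})$. Moreover $|\zeta|r_{y_{j'}wx_j}\approx\rho^{j-j'}$.

For a unit step, the block has norm $O(\rho^{-B})$ because $B$ is admissible. For a jump of
length $m$, either the block vanishes or some $v_j=y'(y_{j'}wx_j)$ is not $m$-resonant. In the
second case the unweighted block has norm at most $\rho^{-(3\delta/4+\eps)m}$, and the weights
cost $O(\rho^{-\delta m/4})$. The last step costs a constant depending on $\rho$.
\end{proof}

\subsection{Proof of Proposition \ref{p:fup}: conclusion}
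Consider first the paths with $G\ge\eps n$. By Lemma \ref{l:path}, their total contribution to
the norm is at most $C_\rho(2C)^n\rho^{-(B-5\eps^2)n}$. If $\rho$ is small enough, this is
$O(R^{B-\eps^2})$.

Let $\Omega$ be the set of the remaining pairs $(y,x)$. For such a pair, at least
$(1-\eps)n-O(m_1)$ indices $j\in[4m_1,n-4m_1]$ have the property that $v_j$ is $m$-resonant for
every $m\in[m_0,m_1]$. Fix $y$ and the prefix $x_{4m_1}$; the number of choices for this prefix
does not depend on $R$. For $j\in[4m_1,n-4m_1]$, formula \eqref{cocycle} gives
\[
q_{v_j}=q_{y_j}+O(\rho^{4m_1}),\qquad p_{v_j}=p_{x_j}+O(\rho^{4m_1}),\qquad
\log t_{v_j}=\log t_{x_j}+c_j+O(\rho^{4m_1}),
\]
with $c_j$ independent of the rest of $x$. By Lemma \ref{l:rare}, if $v_j$ is $m$-resonant,
then $(\log(t_{x_j}/\rho^j),p_{x_j})$ lies in a $4m$-thin set independent of the rest of $x$.
Proposition \ref{p:nc}, applied to the prefixes $x_{n-1}$, now gives the first of the bounds
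\[
\sup_y\sum_{x:(y,x)\in\Omega}e^{V(\bar x)}\lesssim R^{\delta+6\eps},\qquad
\sup_x\sum_{y:(y,x)\in\Omega}e^{V(y)}\lesssim R^{\delta+6\eps}.
\]
The implied constants here depend on $\rho$ and $m_1$.

The second bound follows in the same way after inverting all words. Indeed $t_{\bar v}=t_v$,
Lemma \ref{l:rare} treats $p_v$ and $q_v$ symmetrically, and $\bar y_{n-i}\in Z(s_*\rho^i)$
with $s_*=\rho^{-n}/R$.

By Schur's test with the functions $e^{V(\bar x)/2}$ and $e^{V(y)/2}$, the entries in $\Omega$
form a matrix of norm $O(R^{\delta+6\eps})$. This proves \eqref{bootstrap}, and hence
Proposition \ref{p:fup}. \qed

\section{Proving the non-concentration property}\label{s:entropy}

We prove Proposition \ref{p:nc} by contradiction. Counterexamples produce a stationary process
whose derivative has dimension less than $d$. Comparing two possible futures of the same past
shows that the law of the derivative is nearly invariant under translations at most scales. By
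(W3), these translations span $\A$. This forces the derivative to have dimension $d$.

Entropy $H$ and mutual information $I$ are taken in base $1/\rho$. We write $[z]_m$ for the
half-open cell of level $m$ containing $z$. Put $\upsilon(a)=V(\bar a)/\log(1/\rho)$, and take
$\rho$ so small that $|\upsilon(ab)-\upsilon(a)-\upsilon(b)|\le\eps/2$.

\subsection{A stationary process}
Suppose that the proposition fails for some $m_0$. Then there are counterexamples with
$m_1\to\infty$ and $n\to\infty$. In each of them write $x_j=x_{j-1}\xi_j$, and put
\[
\tau_j=\log\frac{t_{x_j}}{s_*\rho^j},\qquad p_j=p_{x_j}.
\]
The blocks $\xi_j$ have $O(\log(1/\rho))$ letters, and $(\tau_j,p_j)$ stays in a compact set.

Fix the lengths $|\xi_j|$, and the set $T$ of indices satisfying \eqref{thin}. For small $\rho$
there are at most $\rho^{-\eps n/2}$ choices, and we keep the heaviest part of $X$. Choose $x$
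in this part with probability proportional to $e^{V(\bar x)}$. Then
\begin{equation}\label{gibbs}
H(x)+\sum_j\E\,\upsilon(\xi_j)\ge(\delta+5\eps)n .
\end{equation}
Define the \emph{environment} $e_j=(|\xi_j|,1_T(j),(E_{j,m})_m)$, with $E_{j,m}=\emptyset$ for
$m>m_1$. After discarding the cells outside our compact set, each coordinate of $e_j$ takes
finitely many values.

Shift the origin of time to a uniformly random index, and pass to a weak limit. We obtain a
stationary process $(\xi_j,\tau_j,p_j,e_j)_{j\in\Z}$ with $\P(0\in T)\ge1-2\eps$. Closed
conditions survive in the limit. In particular $(\tau_0,p_0)\in E_{0,m}$ for all $m\ge m_0$
when $0\in T$. Also, for $w=\xi_{i+1}\cdots\xi_j$,
\begin{equation}\label{dyn}
\tau_j=\tau_i+\log\frac{t_w}{\rho^{j-i}(q_w-p_i)^2},\qquad p_j=\gamma_w^{-1}(p_i),\qquad
r_w\approx\rho^{j-i}.
\end{equation}

Let $\cE$ be the $\sigma$-algebra generated by the whole environment. It is shift invariant.
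Given $\cE$, a word $\xi_{i+1}\cdots\xi_j$ determines its blocks, so we identify the two. Put
\[
h=\lim_{m\to\infty}\frac1mH(\xi_1\cdots\xi_m\mid\cE),\qquad\bar\upsilon=\E\,\upsilon(\xi_0).
\]
Before the limit, the environment is a function of the time shift. So the entropy of $m$
consecutive blocks, given finitely many coordinates of the environment, is at least
$\frac mnH(x)-o(1)$. This entropy is continuous under weak limits. Hence \eqref{gibbs} gives
$h+\bar\upsilon\ge\delta+5\eps$.

Both $h$ and $\bar\upsilon$ are averages of their values on the ergodic components. On every
component, $h\le\delta$ by \eqref{count}, and $\bar\upsilon\le\delta/3$ for small $\rho$. The
components with $\P(0\in T)=0$ have total weight at most $2\eps$. We may therefore assume that
the process is ergodic and that
\begin{equation}\label{ergodic}
\P(0\in T)>0,\qquad h+\bar\upsilon>\delta+2\eps,\qquad h>0 .
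\end{equation}

Put $c_m=\xi_{-m+1}\cdots\xi_0$. By \eqref{dyn}, $p_0=p_{c_m}+O(\rho^m)$. Define
\[
\Phi(m)=H([\tau_0]_m\mid c_m,\cE).
\]
Thinness gives $\Phi(4m)\le4m(d-\frac\eps2\P(0\in T))+O(1)$. We will reach a contradiction by
showing that
\begin{equation}\label{full}
\liminf_{m\to\infty}\Phi(m)/m\ge d .
\end{equation}

\subsection{Two futures of the same past}
Let $\cP$ be the $\sigma$-algebra generated by $\tau_0$ and $(\xi_j)_{j\le0}$. The point $p_0$
is a function of these blocks. So $\tau_j-\tau_0$ is a function of the blocks up to time $j$.
It follows that $H(\xi_1\cdots\xi_m\mid\cP,\cE)=mh'$, where $h'=H(\xi_1\mid\cP,\cE)\le h$.

In fact $h'=h$. Given the blocks up to time $j$, the cell $[\tau_0]_k$ determines $[\tau_j]_k$
up to $O(1)$ choices. Cutting $Nm$ blocks into $N$ groups gives
\[
Nmh-O(k)\le H(\xi_1\cdots\xi_{Nm}\mid\xi_{\le0},[\tau_0]_k,\cE)
\le N\big(H(\xi_1\cdots\xi_m\mid\xi_{\le0},[\tau_0]_k,\cE)+O(1)\big).
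\]
Let $N$, then $k$, then $m$ tend to infinity. This proves that $h'=h$, and therefore
\begin{equation}\label{indep}
I(\xi_1\cdots\xi_m;\cP\mid\cE)=o(m).
\end{equation}

Let $(\xi_j',\tau_j')_{j\ge1}$ be a second copy of the future, conditionally independent of the
first given $\cP$ and $\cE$. Put
\[
b=\xi_1\cdots\xi_m,\quad b'=\xi'_1\cdots\xi'_m,\quad Y=(b,b'),\quad
\Theta=\tau_m,\quad\Theta'=\tau'_m .
\]
By \eqref{dyn},
\begin{equation}\label{translate}
\Theta'=\Theta+\phi_Y(p_0),\qquad
\phi_Y(p)=\log\frac{t_{b'}(q_b-p)^2}{t_b(q_{b'}-p)^2},\qquad
|\phi_Y'(p)|\approx|q_b-q_{b'}|
\end{equation}
for $p$ near $p_0$. The second derivative of $\phi_Y$ is bounded there.

The two futures share their first $k$ blocks with probability tending to $0$ as $k\to\infty$.
This follows from the ergodic theorem applied to $-\log\P(\xi_1\mid\cP,\cE)$, since $h'>0$.
Hence
\begin{equation}\label{apart}
\lim_{\theta\to0}\ \limsup_{m\to\infty}\ \P(|q_b-q_{b'}|<\theta)=0 .
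\end{equation}

\begin{lem}\label{l:info}
We have $H([\Theta]_m\mid Y,\cE)\le\Phi(m)$ and $I(c_m;[\Theta]_m,Y\mid\cE)=o(m)$. The same
holds for $\Theta'$.
\end{lem}

\begin{proof}
By stationarity $H([\Theta]_m\mid b,\cE)=\Phi(m)$, which gives the first claim. Conditional
independence and \eqref{indep} give $I(\cP;Y\mid\cE)\le2I(\cP;b\mid\cE)=o(m)$. Given $Y$ and
$c_m$, the cells $[\Theta]_m$ and $[\tau_0]_m$ determine each other up to $O(1)$ choices, by
\eqref{dyn}. Thus
\[
H([\Theta]_m\mid Y,c_m,\cE)=H([\tau_0]_m\mid Y,c_m,\cE)+O(1)\ge\Phi(m)-o(m).
\]
So $I(c_m;[\Theta]_m\mid Y,\cE)=o(m)$. Add $I(c_m;Y\mid\cE)=o(m)$.
\end{proof}

\subsection{The past does not concentrate near lines}

\begin{lem}\label{l:lines}
Let $i\ge1$, and let $\cL$ be a random line which is measurable with respect to $(c_i,\cE)$.
For any fixed $C$, the probability that $\dist(p_0,\cL)\le C\rho^{i+k}$ tends to $0$ as
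$k\to\infty$, uniformly in $i$ and $\cL$.
\end{lem}

\begin{proof}
Write $c_{i+k}=\eta c_i$. The function $-\log\P(\xi_0\mid\xi_{>0},\cE)$ has mean $h$. Apply the
ergodic theorem to it and to $\upsilon(\xi_0)$. With probability tending to $1$, uniformly in
$i$ by stationarity,
\[
\P(\eta\mid\xi_{>-i},\cE)\le\rho^{(h-\eps/8)k}\qquad\text{and}\qquad
\upsilon(\eta)\ge(\bar\upsilon-5\eps/8)k .
\]
By \eqref{ergodic}, these inequalities imply
$\P(\eta\mid\xi_{>-i},\cE)\le\rho^{(\delta+5\eps/4)k}e^{V(\bar\eta)}$. On the event in the
statement, $\bar\eta\in\mathcal N(\cL,\bar c_i,\rho^k)$, because
$p_0=q_{\bar c_i\bar\eta}+O(\rho^{i+k})$. By (W3), that event has probability at most
$o(1)+O(\rho^{\eps k/4})$.
\end{proof}

\subsection{End of the proof of Proposition \ref{p:nc}}
Fix a small $\alpha>0$ and a large integer $K$. Choose $\theta$ so that the probability in
\eqref{apart} is less than $\alpha^2$ for large $m$. Choose $k$ so that the probability in
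Lemma \ref{l:lines} is less than $\alpha/2$. Finally, take $k'>k$ large in terms of all of
these, and let $m\to\infty$. The implied constants below do not depend on
$\alpha,K,\theta,k,k'$. In this subsection $\|\cdot\|$ is the total variation norm.

\medskip\noindent\emph{Step 1: approximate invariance.}
By the chain rule and Lemma \ref{l:info},
\[
\sum_{i\le m-k'}I(c_{i+k'};[\Theta]_m,Y\mid c_i,\cE)\le k'\,I(c_m;[\Theta]_m,Y\mid\cE)=o(m),
\]
and the same holds for $\Theta'$. Hence both terms of index $i$ are $o(1)$, uniformly for all
but $o(m)$ integers $i\in[\sqrt m,m-\sqrt m]$. Fix such an $i$, and write
$c_{i+k'}=\eta c_i$.

Let $\omega$ be uniform in the ball of radius $\rho^i$, and independent of everything else. Let
$\nu$ and $\nu'$ be the laws of $(\Theta+\omega,Y)$ and $(\Theta'+\omega,Y)$ given
$(c_i,\cE)$. Let $\nu_\eta$ and $\nu'_\eta$ be their laws given $(\eta c_i,\cE)$. Rounding
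$\Theta$ and $\Theta'$ at level $m$ changes these laws by $O(\rho^{m-i})$. So Pinsker's
inequality gives
\[
\E\|\nu_\eta-\nu\|+\E\|\nu'_\eta-\nu'\|=o(1).
\]
Thus, with probability $1-o(1)$, the set $\mathcal G$ of those $\eta$ for which both norms are
at most $\rho^{k'}$ has conditional probability at least $\frac12$.

Put $P_\eta=p_{\eta c_i}$ and $\mathcal T_\eta(z,Y)=(z+\phi_Y(P_\eta),Y)$. Since
$p_0=P_\eta+O(\rho^{i+k'})$, formula \eqref{translate} gives
$\|\nu'_\eta-\mathcal T_\eta\nu_\eta\|\lesssim\rho^{k'}$. Therefore
\begin{equation}\label{invariant}
\|\mathcal T_\eta\nu-\mathcal T_{\tilde\eta}\nu\|\lesssim\rho^{k'}
\qquad(\eta,\tilde\eta\in\mathcal G).
\end{equation}

\noindent\emph{Step 2: a lattice of translations.}
The points $P_\eta$ lie within $O(\rho^i)$ of $p_{c_i}$. By Lemma \ref{l:lines}, outside an
event of probability $\alpha+o(1)$, the points $P_\eta$ with $\eta\in\mathcal G$ are not all
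within $\rho^{i+k}$ of one line. We can then choose $\eta_0,\dots,\eta_d\in\mathcal G$ such
that the vectors $P_{\eta_j}-P_{\eta_0}$ span a parallelepiped of volume
$\gtrsim\rho^{d(i+k)}$. Consider
\[
u_j(Y)=\phi_Y(P_{\eta_j})-\phi_Y(P_{\eta_0})
=\phi'_Y(P_{\eta_0})(P_{\eta_j}-P_{\eta_0})+O(\rho^{2i}),\qquad1\le j\le d .
\]
When $|q_b-q_{b'}|\ge\theta$, these vectors have length $O(\rho^i)$. For large $m$ they
generate a lattice of covolume $\gtrsim\theta^d\rho^{d(i+k)}$.

Given such a $Y$, let $U$ be uniform among the lattice points in $B(0,\rho^{i-K})$. For other
$Y$, let $U=0$. The lattice has a fundamental domain of diameter $O(\rho^i)$, so every
translate of $U$ gives probability $O(\rho^{dK})$ to each cell of level $i$. It also meets only
$O(1)$ cells of level $i-K$.

Each value of $U$ is a sum of at most $N_0$ vectors $\pm u_j(Y)$, where $N_0$ depends only on
$K,k,\theta$ and $\rho$. Disintegrate \eqref{invariant} over $Y$ and use the triangle
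inequality. It follows that $\nu$ is within $O(N_0\rho^{k'})$ of the law $\tilde\nu$ of
$(\Theta+\omega+U,Y)$ given $(c_i,\cE)$.

\medskip\noindent\emph{Step 3: entropy.}
For a law of $(z,Y)$, consider the quantity $H([z]_i\mid[z]_{i-K},Y)$. It is concave in the
law. It is also uniformly continuous in total variation, since $[z]_i$ takes at most
$\rho^{-dK}$ values given $[z]_{i-K}$.

By concavity and Step 2, its value at $\tilde\nu$ is at least $dK-O(1)$ times the conditional
probability that $|q_b-q_{b'}|\ge\theta$. If $k'$ is large enough, its value at $\nu$ is
smaller by at most $1$. We now average over $(c_i,\cE)$. Dropping the conditioning on $c_i$
only increases the entropy, and removing $\omega$ changes it by $O(1)$. We obtain
\[
H([\Theta]_i\mid Y,\cE)-H([\Theta]_{i-K}\mid Y,\cE)\ge(1-3\alpha)dK-O(1).
\]
This holds for all but $o(m)$ integers $i\in[K,m]$, and the left side is always nonnegative.
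Summing over $i$ and using Lemma \ref{l:info} gives
\[
K\Phi(m)\ge K\,H([\Theta]_m\mid Y,\cE)\ge(m-o(m))\big((1-3\alpha)dK-O(1)\big).
\]
Since $\alpha$ and $K$ are arbitrary, \eqref{full} follows. This contradiction proves
Proposition \ref{p:nc}, and completes the proofs of Theorems \ref{thm:main} and
\ref{thm:gap}. \qed

\begin{thebibliography}{99}
\bibitem{BKS} S. Baker, O. Khalil and T. Sahlsten, \emph{Fourier decay from
$L^2$-flattening}, arXiv:2407.16699.
\bibitem{BD} J. Bourgain and S. Dyatlov, \emph{Fourier dimension and spectral gaps for
hyperbolic surfaces}, Geom. Funct. Anal. 27 (2017), 744--771.
\bibitem{CD} A. Cohen and S. Dyatlov, \emph{A $1/40$ spectral gap for surfaces with
$\delta=1/2$} (earlier version: $1/64$), arXiv:2609.30261.
\bibitem{Dy} S. Dyatlov, \emph{An introduction to fractal uncertainty principle},
J. Math. Phys. 60 (2019), arXiv:1903.02599.
\bibitem{DJ1} S. Dyatlov and L. Jin, \emph{Resonances for open quantum maps and a fractal
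uncertainty principle}, Comm. Math. Phys. 354 (2017), arXiv:1608.02238.
\bibitem{DJ2} S. Dyatlov and L. Jin, \emph{Dolgopyat's method and the fractal uncertainty
principle}, Anal. PDE 11 (2018).
\bibitem{DZ} S. Dyatlov and J. Zahl, \emph{Spectral gaps, additive energy, and a fractal
uncertainty principle}, Geom. Funct. Anal. 26 (2016).
\bibitem{Fr} J. M. Fraser, \emph{Quantitative flatness and obstructions in Fourier analysis},
arXiv:2606.13170.
\bibitem{Fu} H. Furstenberg, \emph{Ergodic fractal measures and dimension conservation},
Ergodic Theory Dynam. Systems 28 (2008).
\bibitem{Ho} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for
entropy}, Ann. of Math. 180 (2014).
\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of
fractal measures}, Ann. of Math. 175 (2012).
\bibitem{JN} D. Jakobson and F. Naud, \emph{On the critical line of convex co-compact
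hyperbolic surfaces}, Geom. Funct. Anal. 22 (2012).
\bibitem{Ka} R. Kaufman, \emph{Continued fractions and Fourier transforms}, Mathematika 27
(1980).
\bibitem{LS} F. Lequen and T. Sahlsten, \emph{Quantitative Fourier decay for
Patterson--Sullivan measures of dimension larger than $1/2$}, arXiv:2607.18010.
\bibitem{LNP} J. Li, F. Naud and W. Pan, \emph{Kleinian Schottky groups, Patterson--Sullivan
measures, and Fourier decay}, Duke Math. J. 170 (2021), arXiv:1902.01103.
\end{thebibliography}

\end{document}
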